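# Piercing cross-intersecting convex sets by boundedly many lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that every member of a finite family $\mathcal A$ of convex sets in $\mathbb R^3$ meets every member of another such family $\mathcal B$. We prove that $\mathcal A$ or $\mathcal B$ can be pierced by an absolute constant number of lines. This answers a question of Martínez-Sandoval, Roldán-Pensado and Rubin. We also show that their general conjecture on colorful Helly families in $\mathbb R^d$ holds exactly when $d\le3$. For pairwise intersecting convex sets in $\mathbb R^d$, we show that the largest codimension allowing a bounded transversal by flats has order $\sqrt d$.

## 1. Introduction

Families $\mathcal A,\mathcal B$ are *cross-intersecting* if $A\cap B\neq\emptyset$ for all $A\in\mathcal A$ and $B\in\mathcal B$. Martínez-Sandoval, Roldán-Pensado and Rubin [MRR] asked whether one of any two cross-intersecting families of convex sets in $\mathbb R^3$ can be pierced by $O(1)$ lines. This is the first open case of their conjecture.

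**Conjecture [MRR].** Let $\mathcal F_1,\dots,\mathcal F_d$ be finite nonempty families of convex sets in $\mathbb R^d$ such that every choice of one set from each family has a common point. Then there are $k_1+\dots+k_d\le d$ such that each $\mathcal F_i$ can be pierced by $O_d(1)$ flats of dimension $k_i$.

Bárány and Kalai [BK, Problems 8.1 and 8.2] highlighted two weaker questions in $\mathbb R^3$. Does some line meet a constant fraction of a pairwise intersecting family? Does some line meet a constant fraction of one of two cross-intersecting families? They also asked which flats work in higher dimensions.

**Previous results.** Bárány [B] treated cylinders and well-rounded sets. Bárány, Dillon, Pálvölgyi and Varga [BDPV] treated two families each lying in parallel planes. The strongest general result is due to Rubin [R], who answered the first fractional question affirmatively.

To my knowledge, the second fractional question was open, as was bounded piercing even when $\mathcal A=\mathcal B$. The usual route to bounded piercing [AK] is unavailable, because lines in $\mathbb R^3$ have neither a fractional Helly theorem [AKMM] nor weak $\varepsilon$-nets [CGH] for convex sets.

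**New results.**

**Theorem 1.** There is an absolute constant $C$ such that, of any two finite cross-intersecting families of convex sets in $\mathbb R^3$, one can be pierced by $C$ lines.

In particular, $C$ lines pierce any finite pairwise intersecting family of convex sets in $\mathbb R^3$, and Problem 8.2 of [BK] has an affirmative answer. The proof gives no explicit value of $C$.

**Theorem 2.** The conjecture of [MRR] is true for $d\le3$ and false for every $d\ge4$.

**Theorem 3.** Every finite pairwise intersecting family of convex sets in $\mathbb R^d$ can be pierced by $O_d(1)$ flats of codimension $\lfloor\sqrt d\rfloor$. For every $\varepsilon>0$ there is such a family in which each flat of codimension at least $\sqrt{8(d+2)}+2$ meets at most an $\varepsilon$-fraction of the members.

For comparison, projection and Rubin's theorem give codimension $2$, and only for a constant fraction of the family.

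**Method.** The starting point is the argument of Keller and Perles [KP]. They compactify space and observe that a family without a finite transversal must concentrate at a *strong point*. There they extract a sequence of sets on widely separated scales.

We apply this dichotomy to lines. In a suitably chosen spherical compactification, a finite net pierces all nondegenerate triangles, and the remaining ones concentrate on *strong lines* (Section 3). This produces separated scales, on which we find the piercing lines (Section 4). A fixed-point version of the duality argument of [AK] replaces weak nets (Section 2).

Ramsey's theorem is also combined with fractional Helly theorems in [R]. The use of a ruled variety in Section 5 is inspired by [CGH].

**Conventions.** We identify $p\in\mathbb R^d$ with the positive ray through $(1,p)\in\mathbb R^{d+1}$. Flats are then linear subspaces, and flats at infinity are allowed but pierce nothing. A *form* is a linear functional on $\mathbb R^{d+1}$.

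We use two facts about semialgebraic set systems of bounded description complexity.

* They and their duals have bounded VC-dimension. Hence they have $\varepsilon$-nets and $\varepsilon$-approximations whose size depends only on $\varepsilon$ and the complexity.
* On a $g$-dimensional ground set they have fractional Helly number $g+1$ [M]. By sampling, if $g+1$ independent, identically distributed random members have a common point with probability at least $\alpha>0$, then some point lies in a random member with probability at least $\beta>0$. Here $\beta$ depends only on $\alpha$ and the complexity.

## 2. Reduction to arrays of points

A pair of lines $(M,M')$ **traps** an ordered pair $(S,T)$ of convex sets if the following holds. Whenever forms $\phi,\phi'$ vanish on $M,M'$ respectively and are both negative on $T$, the pair $(\phi,\phi')$ takes all three sign patterns
$$(+,-),\qquad(+,+),\qquad(-,+)$$
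on $S$. Trapping persists when $S$ or $T$ is enlarged. It holds vacuously if $M$ meets $T$.

Consider an array $(p_{ij})$ of points in $\mathbb R^3$. A *row triangle* is the convex hull of three entries of one row, and a *column triangle* is defined likewise. Triangles are *independent* if no two use a common row or a common column.

**Proposition 4.** There is $k$ with the following property. Every $k\times k$ array with no four entries coplanar contains row triangles $S_1,\dots,S_9$ and column triangles $T_1,\dots,T_9$, all eighteen independent, such that a single pair of lines either traps every $(S_l,T_l)$ or traps every $(T_l,S_l)$.

**Proof of Theorem 1 from Proposition 4.** Replace each set by the convex hull of finitely many points witnessing its intersections. Then thicken the sets slightly. By compactness of the space of lines, it suffices to treat the thickened families. So assume that all sets are compact and that every $A\cap B$ has interior.

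Let $D$ and $\delta>0$ be absolute constants, specified below. Suppose neither family can be pierced by $C$ lines, where $C$ is large in terms of $D$ and $\delta$.

Regard triangles as points of $\mathbb R^9$. A semialgebraic set $X\subset\mathbb R^9$ of complexity at most $D$ is *$\mathcal A$-cheap* if two lines pierce all members of $\mathcal A$ that contain a triangle from $X$. Define $\mathcal B$-cheap sets likewise.

Let $\mu,\mu'$ be probability distributions on $\mathcal A,\mathcal B$. For $A\in\mathcal A$, choose $B_1,B_2,B_3$ independently from $\mu'$, and then a uniform point in each $A\cap B_l$. Let $\nu_A$ be the law of the resulting triangle, and put $\nu=\sum_A\mu(A)\nu_A$. Define $\nu'$ symmetrically.

*Claim.* We can choose $\mu,\mu'$ so that $\nu(X)\le2\delta$ for all $\mathcal A$-cheap $X$, and $\nu'(X)\le2\delta$ for all $\mathcal B$-cheap $X$.

Fix $\mu'$. For each $A$, take a $\delta$-net $N_A$ for $\nu_A$ with respect to sets of complexity at most $D$. It consists of boundedly many triangles in $A$. For $\mathcal A$-cheap $X$, two lines pierce the subfamily
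$$E_X=\{A:N_A\cap X\ne\emptyset\}.$$

Suppose every $\mu$ gave some $E_X$ measure greater than $\delta$. By the minimax theorem, some distribution on the sets $E_X$ would cover each $A$ with probability greater than $\delta$. The relation $A\in E_X$ is semialgebraic in $N_A$ and the coefficients defining $X$. So a $\delta$-net would give boundedly many $E_X$ covering $\mathcal A$, contrary to the choice of $C$.

Thus some $\mu$ has $\mu(E_X)\le\delta$, and hence $\nu(X)\le2\delta$, for all $\mathcal A$-cheap $X$. The inequalities $\nu(X)\le2\delta$ are linear in $\mu$ and closed in $(\mu,\mu')$. The same holds with the families exchanged. Kakutani's fixed-point theorem now proves the claim.

Choose $A_1,\dots,A_k$ from $\mu$ and $B_1,\dots,B_k$ from $\mu'$, and then $p_{ij}$ uniformly in $A_i\cap B_j$, all independently. Proposition 4 applies almost surely. Independent triangles in fixed positions are stochastically independent, with laws $\nu$ or $\nu'$.

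There are boundedly many positions. So, after possibly exchanging the families, nine independent samples from $\nu\times\nu'$ have a common trap with probability bounded below by an absolute constant. Trapping is a semialgebraic condition, and pairs of lines form an $8$-dimensional space. By [M], a fixed pair $(M,M')$ traps a random $(S,T)$ with probability at least $4\eta$, for an absolute constant $\eta>0$.

Put $X_T=\{S:(M,M')\text{ traps }(S,T)\}$. Take an $\eta$-approximation of $\nu$ of bounded size for these sets. Let $Y$ consist of the triangles $T$ for which $X_T$ contains at least a $2\eta$-fraction of the approximation. Then $Y$ contains every $T$ with $\nu(X_T)\ge3\eta$, so
$$\nu'(Y)\ge\eta,\qquad\text{and}\qquad \nu(X_T)\ge\eta\ \text{ for all }T\in Y.$$
The sets $X_T$ and $Y$ have complexity bounded by an absolute constant, which we take as $D$. Put $\delta=\eta/3$.

By the claim, $Y$ is not $\mathcal B$-cheap. Hence some $B\in\mathcal B$ contains a triangle $T\in Y$ and misses both $M$ and $M'$. By separation, there are forms $\phi,\phi'$ that vanish on $M,M'$ respectively and are negative on $B$.

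Let $A\in\mathcal A$ contain a triangle from $X_T$. Then $(\phi,\phi')$ takes three sign patterns on that triangle and the fourth on $A\cap B$. A planar convex set meeting all four closed quadrants contains the origin, so $A$ meets the line $\phi=\phi'=0$. Thus $X_T$ is $\mathcal A$-cheap. This contradicts $\nu(X_T)\ge\eta>2\delta$. ∎

## 3. Strong lines

**Lemma 5.** For $r<n$ and $\varepsilon>0$, there is a finite set $\mathcal N$ of codimension-$r$ subspaces of $\mathbb R^n$ with the following property. If unit vectors satisfy $|u_0\wedge\dots\wedge u_r|\ge\varepsilon$, then some member of $\mathcal N$ contains a positive combination of them.

*Proof.* For a given tuple, take a subspace meeting its span exactly in $\mathbb R(u_0+\dots+u_r)$. This subspace also works for all nearby tuples, and the set of tuples is compact. ∎

A random unit vector $u\in\mathbb R^n$ is *isotropic* if $\mathbb E\,uu^{\mathsf T}=\mathrm{Id}/n$.

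**Lemma 6.** Let $i,j$ be independent random indices, and let $u$ be isotropic, possibly dependent on both. Let $P_i,Q_j$ be orthogonal projections of rank $r$ with $\mathbb E|u-P_iu|\le\varepsilon$ and $\mathbb E|u-Q_ju|\le\varepsilon$. Put $W_i=\mathbb E[uu^{\mathsf T}\mid i]$. Then, in the Frobenius norm,
$$\mathbb E\|W_i-P_i/r\|^2\le \frac rn-\frac1r+4\varepsilon .$$

*Proof.* By independence,
$$\frac rn=\mathbb E\operatorname{tr}(W_iQ_j)\ge\mathbb E\,(Q_ju)^{\mathsf T}W_i(Q_ju)\ge\mathbb E\,u^{\mathsf T}W_iu-2\varepsilon=\mathbb E\operatorname{tr}W_i^2-2\varepsilon.$$
Also $\mathbb E\operatorname{tr}(W_iP_i)\ge1-\varepsilon$. Now expand the square. ∎

Call an array **bad** if no four entries are coplanar and the conclusion of Proposition 4 fails for it. Because of vacuous traps, a sufficiently large bad array satisfies:

**(H)** No line meets nine independent row triangles, or nine independent column triangles.

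Index the standard basis of $\mathbb R^4$ as $e_{ab}$, where $a,b\in\{0,1\}$.

**Lemma 7.** For every $\varepsilon>0$, each sufficiently large bad array has a $6\times6$ subarray with the following property. After an invertible linear map and normalization to unit length, the entries of its $3\times3$ quadrant $(a,b)$ lie within $\varepsilon$ of $e_{ab}$, for all $a,b$.

*Proof.* Take any sequence of bad $k\times k$ arrays with $k\to\infty$. It suffices to find the subarray in one of them.

By Forster's theorem [F], a finite spanning set of vectors in general position becomes isotropic after an invertible linear map and normalization. Let $u_{ij}$ be the resulting unit vectors, and take $i,j$ uniformly at random.

By (H), any line meets an $O(1/k)$-fraction of the row triangles: each triangle it meets shares a row or a column with a maximal independent collection of such triangles. By Lemma 5,
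$$\mathbb E|u_{ij}\wedge u_{ij'}\wedge u_{ij''}|^2\to0.$$
For fixed $i$, this expectation is six times the third elementary symmetric function of the eigenvalues of $W_i$. Hence the projection $P_i$ onto the top two eigenvectors of $W_i$ satisfies $\mathbb E|u_{ij}-P_iu_{ij}|\to0$. Define $Q_j$ likewise for columns. Lemma 6 with $n=4$, $r=2$ gives $\mathbb EP_i\to\mathrm{Id}/2$, and symmetrically $\mathbb EQ_j\to\mathrm{Id}/2$.

Pass to weak limits $\pi,\pi'$ of the laws of $P_i,Q_j$. Identify projections with their ranges, and call the lines in the two supports *strong*. Each strong line of $\pi$ meets each strong line of $\pi'$, since most $u_{ij}$ are close to both $P_i$ and $Q_j$.

We have $\iint\operatorname{tr}(PP')\,d\pi\,d\pi=1$, while the integrand equals $2$ on the diagonal. So two strong lines $P^0,P^1$ of $\pi$ satisfy $\operatorname{tr}(P^0P^1)<1$, which makes them skew. Similarly, $\pi'$ has skew strong lines $Q^0,Q^1$. The four intersections $P^a\cap Q^b$ are therefore linearly independent. Map them to the coordinate axes.

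Let $I^a$ be the set of rows with $P_i$ in a small fixed neighborhood of $P^a$, and define $J^b$ likewise. These sets have size $\Omega(k)$. After halving and relabeling them, $I^0$ precedes $I^1$ and $J^0$ precedes $J^1$.

All but $o(k^2)$ entries of $I^a\times J^b$ lie within $\varepsilon$ of $\pm e_{ab}$. Random selection gives arbitrarily large subsets with no exceptional entries. The bipartite Ramsey theorem makes the sign constant in each quadrant. Finally, change the signs of the coordinates as necessary. ∎

## 4. Proof of Proposition 4

Suppose there are arbitrarily large bad arrays. By the product Ramsey theorem and first-order compactness, there are a real closed field $R\supset\mathbb R$ and an array $(p_{ij})$ over $R$, indexed by real $i,j\in[0,3]$, such that:

* every finite subarray is bad;
* the array is *indiscernible*: the truth of a first-order statement about finitely many entries depends only on the order type of their row indices and the order type of their column indices.

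Lemma 7 holds over $R$ by Tarski's transfer principle. By indiscernibility, its conclusion holds for every $6\times6$ subarray and every real $\varepsilon>0$.

For $u,v\in R$, write $u\ll v$ or $u=o(v)$ if $|u|\le|v|/n$ for all positive integers $n$. Write $u=O(v)$ if $|u|\le n|v|$ for some $n$. Write $u\approx v$ if $u-v\ll v$.

### Step 1. Coordinates

Let $(X_{00},X_{10},X_{01},X_{11})$ be coordinates in the basis $p_{00},p_{30},p_{03},p_{33}$. When $X_{00}>0$, normalize them to $(1,x,y,z)$. Put $\bar x=z/y$ and $\bar y=z/x$.

Entries with indices in $(0,3)$ have four positive coordinates. Moreover, for two such entries $p=p_{ij}$ and $p'=p_{i'j'}$,
$$\begin{aligned}i<i'&\implies x(p)\ll x(p')\ \text{ and }\ \bar x(p)\ll\bar x(p'),\\ j<j'&\implies y(p)\ll y(p')\ \text{ and }\ \bar y(p)\ll\bar y(p').\end{aligned}\tag{1}$$

To see this, apply Lemma 7 to subarrays containing the four corners. After positive rescalings of the basis and the entries, an entry in quadrant $(a,b)$ has coordinate vector $e_{ab}+O(\varepsilon)$. Placing $p$ in that quadrant gives $X_{ab}(p)>0$. Placing $p,p'$ in quadrants $(0,0),(1,0)$ gives $x(p)/x(p')=O(\varepsilon^2)$, and this ratio is unaffected by the rescalings. The other three assertions follow in the same way.

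We will use three symmetries. Transposition exchanges $x$ and $y$. Reversing the column order replaces $(x,y,z)$ by $(z/y,1/y,x/y)$. Reversing the row order is analogous.

### Step 2. Two sequences of segments

For $i\in I=(1,2)$ and $j\in J=(1,2)$, put
$$a_i=[p_{i,i-1},\,p_{i,i+1}],\qquad b_j=[p_{j-1,j},\,p_{j+1,j}].$$
No two of these segments use a common row or column, so finitely many of them extend to independent triangles. **It suffices to find one pair of lines that traps $(a_i,b_j)$ for nine values of $i$ and nine values of $j$.** This contradicts badness.

Statements about these segments depend only on the order of the $i$'s and the order of the $j$'s. Whenever we fix finitely many segments to define constants, we shrink $I,J$ to open intervals avoiding their indices. Indiscernibility then holds for statements involving those constants too.

For $w\in a_i$, $q\in b_j$ and $q'\in b_{j'}$ with $j<j'$, we claim
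$$y(w)\le y(q)\implies\bar y(w)\ll\bar y(q'),\qquad y(w)\ge y(q')\implies\bar y(q)\ll\bar y(w).\tag{2}$$

By (1) and the insertion of intermediate indices, it suffices to treat endpoints $q,q'$, with $<$ in place of $\ll$. Suppose $y(w)\le y(q)$ and $\bar y(w)\ge\bar y(q')$. The forms $y-y(q)$ and $z-\bar y(q')x$ have signs

* $(-,-)$ and $(+,+)$ at the ends of $a_i$;
* $(\le0,\ge0)$ at $w$;
* $(+,-)$ at $p_{ij''}$, for $j<j''<j'$.

Their common zero line therefore meets $\operatorname{conv}(a_i\cup\{p_{ij''}\})$. By indiscernibility this holds for all $i\in I$ and all $j''\in(j,j')$, contradicting (H). The second implication, and the transposed version of (2), are proved in the same way.

Let $\mathcal X\subset R$ be the order-convex hull of the values of $x$ on the $a_i$, $i\in I$. Define $\mathcal Y$ likewise from $y$ and the $b_j$. These sets shrink when $I,J$ do. The coordinate $y$ takes every value of $\mathcal Y$ on $a_i$, and $x$ takes every value of $\mathcal X$ on $b_j$. *All estimates below refer to these parts of the segments.* Write the supporting lines as
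$$a_i:\ x=s+s'y,\ \ z=\sigma'+\sigma y;\qquad b_j:\ y=r+r'x,\ \ z=\rho'+\rho x.$$

We use the following **dominance principle**. In a polynomial in $y$ whose coefficients are fixed semialgebraic functions of $a_i$, all terms but one are infinitesimal relative to that one, throughout $\mathcal Y$. Its exponent is independent of $i$. Indeed, comparing two terms at the $y$-coordinate of the first endpoint of $b_j$ gives the same answer for all $i,j$, and these $y$-coordinates have infinite ratios.

Applied to $x$ and $z$, this shows that on $a_i$ the function $\bar y=z/x$ is $\approx$ a constant times $y^{-1}$, $1$ or $y$. By (2), it increases by infinite factors along $\mathcal Y$. So the last case holds, which means $x\approx s$ and $z\approx\sigma y$. The same reasoning applies to $b_j$. With $x_i=s$, $\Lambda_i=\sigma/s$, $y_j=r$ and $\Lambda_j'=\rho/r$, we obtain
$$a_i:\ x\approx x_i,\ \ z\approx\Lambda_ixy;\qquad b_j:\ y\approx y_j,\ \ z\approx\Lambda'_jxy.\tag{3}$$
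All these numbers are positive, and the sequences $x_i$ and $y_j$ increase by infinite factors. From (2) and its transpose,
$$\Lambda_iy_j\ll\Lambda'_{j'}y_{j'}\quad(j<j'),\qquad \Lambda_ix_i\ll\Lambda'_jx_{i'}\quad(i<i').\tag{4}$$

### Step 3. The case $\Lambda_i\not\approx\Lambda'_j$

For positive $u,v$, write $u\prec v$ if $u<v$ and $u\not\approx v$. A reversal inverts $\Lambda_i$ and $\Lambda_j'$ up to $\approx$, and transposition exchanges them. We may therefore assume $\Lambda'_j\prec\Lambda_i$.

Both sequences are monotone, by indiscernibility. Fix one term of each, and shrink $I,J$ so that no remaining term lies strictly between these two. Rescale $z$ so that $\Lambda'_j\prec1\prec\Lambda_i$. There is room to vary the scale by a real factor, so we can also ensure $\Lambda_i\Lambda'_j\not\approx1$. After a transposition and a reversal if necessary,
$$\Lambda'_j\prec1\prec\Lambda_i\Lambda'_j.$$

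Fix $i_0<i_1$, and put $t_0=x_{i_0}$, $t_1=x_{i_1}$. We show that the two lines $\{x=t,\ z=ty\}$, for $t=t_0,t_1$, trap $(a_i,b_j)$ whenever $i_0<i<i_1$.

At the point of $b_j$ with $x=t$ we have $z<ty$. So a form that vanishes on the line and is negative on $b_j$ is a positive multiple of
$$\phi_t=z-ty-\beta_t(x-t)$$
for some $\beta_t$. Evaluate it on $b_j$ at a point with $x\ll t$, and at a point with $t\ll\Lambda'_jx$, which exists by (4). This gives
$$(1-o(1))\Lambda'_jy_j\le\beta_t\le(1+o(1))y_j.$$

By (4), $t_0\ll x_i<\Lambda_ix_i\ll t_1$. So as $y$ increases along $a_i$, the form $\phi_{t_0}$ turns positive at $y\approx\beta_{t_0}/\Lambda_i$, and $\phi_{t_1}$ turns negative at $y\approx\beta_{t_1}$. Both values lie in $\mathcal Y$, by (4). The first is smaller, because $1\prec\Lambda_i\Lambda'_j$. All three sign patterns occur, and this case is finished.

### Step 4. The remaining case: choosing a quadric

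Now all $\Lambda_i,\Lambda'_j$ are $\approx$ one constant, which we scale to $1$. Call a linear coordinate system *flat* if the segments cover the ranges $\mathcal Y,\mathcal X$ with $X_{00}>0$, and (3) holds with $\Lambda_i=\Lambda_j'=1$. In a flat system, for $y\in\mathcal Y$,
$$s\approx\sigma\approx x_i,\qquad s'y\ll x_i,\qquad\sigma'\ll x_iy,$$
and similarly for $b_j$. The symmetries preserve flatness, with $x_i$ or $y_j$ inverted under the corresponding reversal.

The height $h=z-xy$ restricts to a quadratic polynomial $f_i(y)$ on the line of $a_i$, and to $g_j(x)$ on the line of $b_j$. By dominance,
$$f_i(y)\approx F_iy^e,\qquad g_j(x)\approx H_jx^c,\qquad c,e\in\{0,1,2\}.$$
Call the system *separating* if $F_iy_j^e\not\approx H_jx_i^c$.

**Claim.** After shrinking $I,J$, there is a separating flat system.

*Proof.* Let $G_{ij}$ be the determinant of the vectors
$$(1,s,0,\sigma'),\quad(0,s',1,\sigma),\quad(1,0,r,\rho'),\quad(0,1,r',\rho).$$
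It is nonzero, because no four entries of the array are coplanar. The $xy$-projections of $a_i,b_j$ cross at a point with $x^*\approx x_i$ and $y^*\approx y_j$. With a fixed sign convention,
$$G_{ij}=(1-s'r')\bigl(f_i(y^*)-g_j(x^*)\bigr)\approx f_i(y^*)-g_j(x^*).\tag{5}$$

Equivalently, $G_{ij}$ is the wedge product of the bivectors of the two lines, normalized by $X_{00}\wedge X_{01}=1$ and $X_{00}\wedge X_{10}=1$ respectively. Column reversal thus divides $|G_{ij}|$ by $r\rho-r'\rho'\approx y_j^2$. It follows that $|G_{ij}|/(x_iy_j)$ is invariant under the symmetries, up to $\approx$. This quantity is monotone in $j$, so after a column reversal if necessary,
$$G_{ij'}/y_{j'}=O(G_{ij}/y_j)\qquad(j<j').\tag{6}$$

Fix $j_1<j_2<j_3$, and abbreviate these indices to $1,2,3$. Put $w=(X_{00},X_{10})^{\mathsf T}$ and $w'=(X_{01},X_{11})^{\mathsf T}$. The line of $b_j$ is $w'=L_jw$, where
$$L_j=\begin{pmatrix}r&r'\\ \rho'&\rho\end{pmatrix}.$$
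Define new coordinates by
$$\tilde w=w-L_3^{-1}w',\qquad\tilde w'=N(w'-L_1w),\qquad N=y_2(\mathrm{Id}-L_3^{-1}L_2)(L_2-L_1)^{-1}.$$

For $x\in\mathcal X$, put $\Delta=\operatorname{diag}(1,x)$. Flatness gives $\Delta^{-1}L_j\Delta=y_j(\mathrm{Id}+o(1))$, and hence $\Delta^{-1}N\Delta=\mathrm{Id}+o(1)$. So the change of coordinates has determinant $\approx1$. At points of our segments with $y_1\ll y\ll y_3$, it multiplies each coordinate by $1+o(1)$.

The new system is therefore flat on $I\times(j_1,j_2)$. The normalizations of the bivectors there change by factors $\approx1$, as one sees by evaluating them at two points of the segment whose $y$-coordinates (for $a_i$) or $x$-coordinates (for $b_j$) have ratio $2$. Thus $\tilde G_{ij}\approx G_{ij}$.

Put $\mathbf r(t)=(1,0,t,0)\wedge(0,1,0,t)$. Written in the new coordinates, the old bivectors of $b_1,b_2,b_3$ are multiples of
$$\mathbf r(0),\qquad\mathbf r(y_2),\qquad(0,0,1,0)\wedge(0,0,0,1).$$
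The respective factors are
$$\det(\mathrm{Id}-L_3^{-1}L_1)\approx1,\qquad\det(\mathrm{Id}-L_3^{-1}L_2)\approx1,\qquad\det\bigl(N(L_3-L_1)\bigr)\approx y_3^2.$$
By the identity in (5), the product of the normalized bivector of $a_i$ with $\mathbf r(t)$ is $\tilde f_i(t)$. So these three products determine $\tilde f_i(0)$, $\tilde f_i(y_2)$ and the leading coefficient of $\tilde f_i$. Consequently
$$\tilde f_i(y)=G_1\Bigl(1-\frac y{y_2}\Bigr)+G_2\frac y{y_2}+G_3\frac{y(y-y_2)}{y_3^2},\qquad\text{where }G_l\approx G_{il}.$$
For $j_1<j<j_2$ and $y\approx y_j$, condition (6) now gives
$$\tilde f_i(y)=(1+o(1))G_{i1}+O(G_{ij}).$$

Suppose the new system is not separating. Then (5) gives $G_{ij}\ll\tilde f_i(y^*)\approx\tilde g_j(x^*)$. Hence
$$G_{ij}\ll G_{i1}\approx\tilde H_jx_i^{\tilde c}\qquad\text{for some }\tilde c\in\{0,1,2\}.$$
By indiscernibility, the old system then satisfies both of the following:

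1. $G_{ij'}\ll G_{ij}$ whenever $j<j'$;
2. $G_{ij}/x_i^{\tilde c}\approx G_{i'j}/x_{i'}^{\tilde c}$ for all $i,i',j$.

Return to the old system. If $\tilde c=2$, reverse the rows, which changes this exponent to $0$. Thus $\tilde c\in\{0,1\}$. By statement 2, the transpose of (6) holds, while the transpose of statement 1 fails. So the transposed construction yields a separating system. ∎

### Step 5. Making one sequence much closer to the quadric

Work in a separating flat system. Column reversal replaces $h$ by $-h/y^2$ and $e$ by $2-e$, and it preserves separation. Row reversal acts similarly on $c$. So we may assume $c,e\in\{0,1\}$.

Put $\omega=h/(x^cy^e)$. Then $\omega\approx\alpha_i:=F_i/x_i^c$ on $a_i$ and $\omega\approx\gamma_j:=H_j/y_j^e$ on $b_j$, with $\alpha_i\not\approx\gamma_j$.

Suppose that neither $\alpha_i\ll\gamma_j$ nor $\gamma_j\ll\alpha_i$. Then $\gamma_j/\alpha_i$ is infinitesimally close to a real number other than $0$ and $1$, independent of $i,j$. So $\gamma_j\approx K$ for a constant $K$, and flatness gives $Kx^cy^e\ll xy$ on $\mathcal X\times\mathcal Y$.

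In this situation replace $z$ by $z-Kx^cy^e$ if $(c,e)\ne(1,1)$, and by $z/(1+K)$ otherwise. The change is linear and preserves flatness. It replaces $\omega$ by $(1+o(1))(\omega-K)$.

In every case, after transposing if necessary, we have a flat system and numbers $\alpha_i$ such that
$$\omega\approx\alpha_i\ne0\ \text{ on }a_i,\qquad\omega\ll\alpha_i\ \text{ on }b_j,\qquad\text{for all }i,j.\tag{7}$$
By indiscernibility, the $\alpha_i$ have a common sign $\theta\in\{\pm1\}$.

### Step 6. The trap

Fix nine indices $i$ and nine indices $j$. Choose $t_0,t_1\in\mathcal X$ with $t_0\ll x_i\ll t_1$ for these $i$. We use $t\in\{t_0,t_1\}$ if $c=1$, and $t\in\{t_1,2t_1\}$ if $c=0$.

By (7), there is $\kappa>0$ such that $\kappa\ll\alpha_i$ for the nine $i$, and $|\omega|<\kappa$ at the finitely many points of the nine $b_j$ with $x\in\{t/2,t,3t/2\}$. For $\tau=\pm1$, define the line
$$M(t,\tau)=\{x=t,\ \ z=ty+\tau\kappa t^cy^e\}.$$
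Evaluation at the point of $b_j$ with $x=t$ shows that a form vanishing on $M(t,\tau)$ and negative on $b_j$ is a positive multiple of
$$\phi=\tau\bigl[h+(x-t)(y-\beta)\bigr]-\kappa t^cy^e$$
for some $\beta$. The bracket equals $z-ty-\beta(x-t)$, so $\phi$ is indeed affine.

Put $\delta=\kappa t^{c-1}y_j^e$. At the three points of $b_j$ with $x=t/2,\,t,\,3t/2$, we have $h=O(t\delta)$. The second difference of $g_j$ at these points is $-r't^2/2$. Thus $r't=O(\delta)$, and $y=r+O(\delta)$ at all three points. Negativity of $\phi$ at $x=t/2$ and at $x=3t/2$ now gives
$$\beta=r+O(\delta).$$

Next restrict $\phi$ to $a_i$. Put $h^*=|\alpha_i|x_i^cy_j^e$. Flatness gives $h^*\ll x_iy_j$, and our choices of $t$ give $\delta\ll y_j$. Also $|x-t|\approx\max(x_i,t)$. So the term $(x-t)(y-\beta)$ dominates $\phi$ at $y=y_j/2$ and at $y=2y_j$, and $\phi$ has exactly one zero between them.

Use the parameter $v=\theta(y-r)$ on $a_i$. The slope of $\phi$ in $v$ has sign $\theta\tau\operatorname{sign}(x_i-t)$. Solving $\phi=0$ gives first $y\approx y_j$, and then
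$$v=(1+o(1))\frac{h^*}{t-x_i}+O(\delta).$$

* **If $c=1$,** use $M(t_0,\theta)$ and $M(t_1,\theta)$. Here $\delta\ll h^*/x_i$. The first form is increasing, with zero at $v\approx-h^*/x_i$. The second is decreasing, with zero at $v=o(h^*/x_i)$.
* **If $c=0$,** use $M(2t_1,-\theta)$ and $M(t_1,\theta)$. Here $\delta\ll h^*/t_1$. The first form is increasing, with zero at $v\approx h^*/(2t_1)$. The second is decreasing, with zero at $v\approx h^*/t_1$.

In both cases the increasing form vanishes before the decreasing one. So the patterns $(-,+),(+,+),(+,-)$ all occur on $a_i$. The two lines trap all the chosen pairs $(a_i,b_j)$, contradicting badness. This proves Proposition 4, and with it Theorem 1. ∎

## 5. Higher dimensions

### A construction

Fix integers $l,q\ge1$, and put $m=q(l+1)$ and $d=2l+m$.

**Lemma 8.** There is $g=g(d)$, and for every $N>l$ there is $E=E(N,l,q)$, with the following property. For every $n$ there are bounded convex sets $A_1,\dots,A_n$ and compact convex sets $B_1,\dots,B_N$ in $\mathbb R^d$ such that:

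1. the closure of each $A_i$ meets each $B_j$;
2. every $(m-1)$-flat meets fewer than $E$ of the $A_i$;
3. every $(d-q-1)$-flat meets at most $g$ of the $B_j$.

*Proof.* Let $\Theta$ be the unit cube in the $m$-dimensional space of polynomial maps $\mathbb R\to\mathbb R^q$ of degree at most $l$. For $1\le j\le N$, let $\Phi_j:\mathbb R^q\to\mathbb R^d$ be an affine map whose coefficients are within a small $\varepsilon$ of those of
$$\Phi_j^0(v)=(j,j^2,\dots,j^{2l};\ v,jv,\dots,j^lv).$$
For $\theta\in\Theta$, put
$$A_\theta=\Bigl\{\sum_j\lambda_j\Phi_j(\theta(j)):\ \lambda_j>0,\ \sum_j\lambda_j=1\Bigr\}.$$
We first show, with constants depending only on $N,l,q$, that
$$A_\theta\cap A_{\theta'}\ne\emptyset\implies|\theta-\theta'|=O(\varepsilon).\tag{8}$$

Extend the affine maps to linear maps $\mathbb R^{q+1}\to\mathbb R^{d+1}$. A common point gives $\sum_j\Phi_jw_j=0$, where
$$w_j=\lambda_j(1,\theta(j))-\lambda_j'(1,\theta'(j)).$$
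Let $\lambda>0$ be the $(l+1)$-st largest of the numbers $\lambda_j+\lambda_j'$. Outside the $l+1$ indices with the largest values, $w_j=O(\lambda)$. By the Vandermonde determinant, for any $l+1$ indices the map $(w_j)\mapsto\sum\Phi_jw_j$ is injective, uniformly for small $\varepsilon$. Hence $w_j=O(\lambda)$ for all $j$, and so $\sum_j\Phi_j^0w_j=O(\varepsilon\lambda)$.

Put $\xi=\theta-\theta'$. There is a form of norm $O(|\xi|)$ whose value at $\Phi^0_j(1,v)$ is $\xi(j)\cdot(2v-\theta(j)-\theta'(j))$, for all $j$ and $v$. Applying it gives
$$\sum_j(\lambda_j+\lambda'_j)|\xi(j)|^2=O(\varepsilon\lambda|\xi|).$$
The left side is $\Omega(\lambda|\xi|^2)$, because $\deg\xi\le l$. This proves (8).

By semialgebraic choice, assign to each $p\in\bigcup_\theta A_\theta$ a parameter $\chi(p)$ with $p\in A_{\chi(p)}$, semialgebraically in $p$ and the maps $\Phi_j$. The image under $\chi$ of an $(m-1)$-flat has dimension less than $m$, and its complexity is bounded in terms of $N,l,q$. So it lies in the zero set of a nonzero polynomial of degree at most some $D_0=D_0(N,l,q)$.

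Put $E=\binom{m+D_0}{m}$. Choose generic $\theta_1,\dots,\theta_n\in\Theta$, so that no such polynomial vanishes at $E$ of them. This property survives small perturbations of the $\theta_i$. By (8), the sets $A_i=A_{\theta_i}$ satisfy assertion 2 once $\varepsilon$ is small enough.

Let $B_j$ be the image under $\Phi_j$ of a cube containing all values $\theta(j)$. This gives assertion 1.

Finally, choose the $\Phi_j$ generically. For a fixed $(d-q-1)$-flat, the maps whose image meets it form a set of codimension at least one. Such flats form a space of dimension $(d-q)(q+1)\le d^2$. A dimension count gives assertion 3 with $g=d^2$. ∎

Write $B^\eta$ for the closed $\eta$-neighborhood of $B$. By compactness, assertion 3 also holds for the sets $B_j^{\eta_0}$, for some $\eta_0>0$. By assertion 1, for any $\eta>0$, each $A_i$ contains a polytope meeting all the sets $B_j^\eta$.

### Proof of Theorem 2

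We use two results from [MRR].

* Under the hypothesis of the conjecture, either one family is pierced by $O_d(1)$ points, or all families are pierced by $O_d(1)$ lines.
* For cross-intersecting $\mathcal A,\mathcal B$ in $\mathbb R^d$, either $\mathcal A$ has a common point, or $d$ hyperplanes pierce $\mathcal B$.

The first result settles $d\le2$. For $d=3$, it lets us assume $k_3=0$. By Theorem 1, we may also assume that boundedly many lines pierce $\mathcal F_1$. The second result then gives $(k_1,k_2)=(0,3)$ or $(1,2)$.

For $d=4$, apply Lemma 8 with $l=q=1$, taking $N$ large and then $n$ large. Replace each $B_j$ by $B_j^{\eta_0}$, and each $A_i$ by a polytope inside it meeting all these sets. The two families are cross-intersecting. The first needs arbitrarily many lines, and the second needs arbitrarily many planes. So $k_1+k_2\ge2+3>4$. Let each of the other two families consist of one large cube.

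For $d>4$, multiply all these sets by $\mathbb R^{d-4}$. For each new coordinate, add a family of many parallel hyperplanes orthogonal to it. Each new family needs $k_i\ge1$, so $\sum_i k_i\ge d+1$. ∎

### Proof of Theorem 3

*Existence of the transversal.* Put $r=\lfloor\sqrt d\rfloor$. As before, assume that the sets are compact and that pairwise intersections have interior.

For a distribution $\mu$ on the family, choose $K,K'$ independently from $\mu$, and choose $p$ uniformly in $\{1\}\times(K\cap K')$. By Tyler's theorem [T], there is a unique positive definite $L_\mu$ of determinant one for which $u=L_\mu p/|L_\mu p|$ is isotropic. It is the minimizer of $\mathbb E\log|Lp|$. This objective is a convex combination of finitely many fixed continuous functions of $L$, each tending to infinity with $\|L\|$. So $L_\mu$ depends continuously on $\mu$.

Take $\mathcal N$ from Lemma 5 with $n=d+1$ and a small $\varepsilon=\varepsilon(d)$. Suppose that no collection $L_\mu^{-1}\mathcal N$ pierces the whole family. Then the open sets
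$$U_K=\{\mu:\ \text{every member of }L_\mu^{-1}\mathcal N\text{ misses }K\}$$
cover the simplex of distributions. A subordinate partition of unity maps this simplex to itself. At a Brouwer fixed point $\mu$, every $K$ in the support of $\mu$ is missed by $L_\mu^{-1}\mathcal N$.

For each such $K$, any $r+1$ unit vectors in the cone $L_\mu K$ have wedge product of norm less than $\varepsilon$. Greedy selection shows that all its unit vectors lie within $\varepsilon^{1/r}$ of one $r$-dimensional subspace. Lemma 6 gives
$$0\le \frac r{d+1}-\frac1r+4\varepsilon^{1/r}.$$
Since $r^2<d+1$, this is false for small $\varepsilon$.

*The counterexample.* Use Lemma 8 with $q=2l$, so that the ambient dimension is $2(l+1)^2-2$. Consider flats $F$ of dimension $m-q-2$, that is, of codimension $4l+2$.

For $j=1,\dots,N$ in turn, choose polytopes $A_{ij}\subset A_i$, $1\le i\le n$, each meeting all the sets $B_{j'}^{\eta_{j-1}}$. If $F$ misses $B_j$ but meets $\operatorname{conv}(A_{ij}\cup B_j)$, then $\operatorname{aff}(F\cup B_j)$ meets $A_i$. This affine hull has dimension at most $m-1$, so this happens for fewer than $E$ indices $i$.

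By compactness, we can therefore choose $0<\eta_j<\eta_{j-1}$ so that every $F$ at distance at least $\eta_0$ from $B_j$ meets fewer than $E$ of the sets
$$K_{ij}=\operatorname{conv}(A_{ij}\cup B_j^{\eta_j}),\qquad1\le i\le n.$$

The sets $K_{ij}$ intersect pairwise. Those with the same $j$ share $B_j$, and for $j'<j$ the polytope $A_{ij}$ meets $B_{j'}^{\eta_{j'}}$. Each $F$ meets at most a fraction $g/N+E/n$ of them, and this can be made arbitrarily small.

For an arbitrary dimension $d$, take $l+1=\lceil\sqrt{(d+2)/2}\,\rceil$ and project the example onto $\mathbb R^d$. Preimages of flats have the same codimension, and $4l+2<\sqrt{8(d+2)}+2$. ∎
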